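\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath}
\usepackage{latexsym}

\title{Optimal stability of the Pr\'ekopa-Leindler inequality for log-concave functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\\}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\conv}{{\rm conv}\,}
\newcommand{\Var}{{\rm Var}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theo}[lemma]{THEOREM}
\newtheorem{coro}[lemma]{COROLLARY}
\newtheorem{prop}[lemma]{PROPOSITION}

\begin{document}

\maketitle

\begin{abstract}
For log-concave functions on $\R^n$, a deficit $\varepsilon$ in the Pr\'ekopa-Leindler inequality with parameter $\lambda$ is shown to force an $L_1$ distance at most $100\sqrt{n\varepsilon/\min\{\lambda,1-\lambda\}}$. This order is optimal in $n$, $\varepsilon$ and $\lambda$. The same order is obtained for arbitrary measurable functions when $\varepsilon$ is below an explicit threshold.
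\end{abstract}

\noindent MSC Subject Index: 26D15, 52A40

\section{Introduction}

We denote the Lebesgue measure of $X\subset\R^n$ by $|X|$ and its convex hull by $\conv X$. Throughout, $c>1$ is an absolute constant whose value may change from one occurrence to the next.

For convex bodies $K,L\subset\R^n$, let $\sigma(K,L)$ be the larger of the two volumes divided by the smaller. Let $A(K,L)$ be the least volume of the symmetric difference of homothetic copies of $K$ and $L$ of volume one. Figalli, Maggi, Pratelli \cite{FMP09,FMP10} strengthened the Brunn-Minkowski inequality to
\begin{equation}
\label{FMP}
|K+L|^{\frac1n}\geq \left(|K|^{\frac1n}+|L|^{\frac1n}\right)
\left[1+\frac{\gamma_n}{\sigma(K,L)^{\frac1n}}\,A(K,L)^2\right],
\end{equation}
with $\gamma_n$ of order $n^{-14}$. Segal \cite{Seg12} reached $n^{-7}$, and Kolesnikov, Milman \cite{KoM} reached $n^{-5}$ up to a factor governed by the Kannan-Lov\'asz-Simonovits constant. Harutyunyan \cite{Har18} showed that $\gamma_n\leq cn^{-2}$ is necessary, and conjectured that $n^{-2}$ is the true order.

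This paper is about the functional counterpart of \eqref{FMP}. Fix $\lambda\in(0,1)$ and set $\tau=\min\{\lambda,1-\lambda\}$. Let $f,g,h:\R^n\to[0,\infty)$ be measurable with positive finite integrals, and let
\begin{equation}
\label{PLcond}
h((1-\lambda)x+\lambda y)\geq f(x)^{1-\lambda}g(y)^\lambda\mbox{ \ for all $x,y\in\R^n$}.
\end{equation}
The Pr\'ekopa-Leindler inequality \cite{Pre73,Lei72} states that $\int h\geq(\int f)^{1-\lambda}(\int g)^\lambda$. By Dubuc \cite{Dub77}, equality forces the three functions to be multiples of translates of one log-concave function. For $\varepsilon\in(0,1]$, we call $(f,g,h)$ an {\it $\varepsilon$-extremal triple} if \eqref{PLcond} holds and
$$
\int_{\R^n} h\leq(1+\varepsilon)\left(\int_{\R^n} f\right)^{1-\lambda}\left(\int_{\R^n} g\right)^\lambda.
$$
Stability with error $\omega$ means that for $a=\int g/\int f$ and some $w\in\R^n$,
\begin{equation}
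\label{stab}
\begin{array}{rcl}
\int_{\R^n}|f(x)-a^{-\lambda}h(x-\lambda w)|\,dx&\leq&\omega\int_{\R^n} f,\\[1ex]
\int_{\R^n}|g(x)-a^{1-\lambda}h(x+(1-\lambda)w)|\,dx&\leq&\omega\int_{\R^n} g.
\end{array}
\end{equation}
B\"or\"oczky, De \cite{BD21} proved \eqref{stab} for log-concave $h$ with $\omega=c^nn^n(\varepsilon/\tau)^{1/19}$. We find the optimal error under the same hypothesis.

\begin{theo}
\label{main}
If $(f,g,h)$ is an $\varepsilon$-extremal triple on $\R^n$ and $h$ is log-concave, then \eqref{stab} holds with
$$
\omega=100\sqrt{\frac{n\varepsilon}{\tau}}.
$$
\end{theo}
\noindent{\bf Remark } For all $n$, $\lambda$ and $\varepsilon\leq\tau/n$, there is a log-concave $\varepsilon$-extremal triple for which \eqref{stab} requires $\omega\geq\frac12\sqrt{n\varepsilon/\tau}$ (see Section~\ref{secmain}). For larger $\varepsilon$, it is enough to note that \eqref{stab} always holds with $\omega=3$.\\

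The first stability results, for $n=1$ and for even functions, are due to Ball, B\"or\"oczky \cite{BB10,BB11}. After \cite{BD21}, B\"or\"oczky, Figalli, Ramos \cite{BFR} treated all measurable functions with a small exponent of $\varepsilon$, and Figalli, Ramos \cite{FiR} obtained the exponent $\frac12$ in special cases. Figalli, van Hintum, Tiba \cite{FHT} proved $\omega=C_{n,\lambda}\sqrt{\varepsilon}$ in general, and $\omega=n^{O(n)}\sqrt{\varepsilon/\tau}$ if $f$ or $g$ is log-concave. Machado, Ramos \cite{MaR} lowered the latter to $c^n\sqrt{\varepsilon/\tau}$. To our knowledge, this exponential bound was the best one even when all three functions are log-concave.

Let $\widetilde L_1(f,g)$ be the infimum of the $L_1$ distances between $f/\int f$ and the translates of $g/\int g$. The analogue of \eqref{FMP} reads as follows.

\begin{coro}
\label{corpair}
If $f,g$ are log-concave functions on $\R^n$ with positive finite integrals, then every $h$ as in \eqref{PLcond} satisfies
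$$
\int_{\R^n} h\geq\left(1+\frac{\tau}{10^4\,n}\,\widetilde L_1(f,g)^2\right)
\left(\int_{\R^n} f\right)^{1-\lambda}\left(\int_{\R^n} g\right)^\lambda.
$$
\end{coro}

The case of indicator functions confirms Harutyunyan's conjecture.

\begin{coro}
\label{corbodies}
For convex bodies in $\R^n$, \eqref{FMP} holds with $\gamma_n=(200n)^{-2}$.
\end{coro}

For $m$ functions, the error in \cite{BD21} is $c^nn^nm^5(\varepsilon/(m\tau))^{1/19}$. Here it depends on $m$ only through the smallest weight.

\begin{coro}
\label{cormany}
Let $m\geq2$, let $\lambda_1,\ldots,\lambda_m\geq\tau>0$ have sum $1$, let $f_1,\ldots,f_m$ be log-concave probability densities on $\R^n$, and let
$h(z)=\sup_{z=\sum\lambda_ix_i}\prod f_i(x_i)^{\lambda_i}$. If $\int h\leq1+\varepsilon$ with $\varepsilon\in(0,1]$, then there are $w_i\in\R^n$ with $\sum\lambda_iw_i=o$ and
$$
\int_{\R^n}|f_i(x)-h(x+w_i)|\,dx\leq c\sqrt{\frac{n\varepsilon}{\tau}}\mbox{ \ for $i=1,\ldots,m$}.
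$$
\end{coro}

Our second theorem makes no concavity assumption.

\begin{theo}
\label{general}
Let $(f,g,h)$ be any $\varepsilon$-extremal triple on $\R^n$. Then \eqref{stab} holds, and $\int|h-\tilde h|\leq\omega\int h$ for some log-concave $\tilde h$, in both of the following cases:
\begin{description}
\item{(i)} $\omega=c\sqrt{n\varepsilon/\tau}+(cn/\tau)^{n+2}\,\varepsilon$;
\item{(ii)} $\lambda=\frac12$ and $\omega=c\,(n^4\varepsilon)^{1/3}$.
\end{description}
\end{theo}

By (i), the optimal order $\sqrt{n\varepsilon/\tau}$ is valid for all measurable functions once $\varepsilon\leq(\tau/(cn))^{2n+4}$. Part (ii) seems to be the first estimate for such functions that is polynomial in $n$. We do not know whether the second term in (i) can be dropped. In particular, if only one of $f,g$ is log-concave, then there remains a range of $\varepsilon$ in which \cite{MaR} is the better estimate.

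Section~\ref{secidea} describes the method and its sources. Sections~\ref{secmoment}--\ref{secmain} prove Theorem~\ref{main} and the corollaries, and Sections~\ref{sectight} and \ref{secgeneral} prove Theorem~\ref{general}.

\section{Ideas behind Theorems~\ref{main} and \ref{general}}
\label{secidea}

Theorem~\ref{main} follows from the existence of an efficient common majorant.

\begin{theo}
\label{majorant}
Let $f,g$ be bounded probability densities on $\R^n$ with bounded support. Let $h$ be log-concave, satisfy \eqref{PLcond}, and have $\int h\leq e^\delta$ with $\delta>0$. Then there are a log-concave probability density $p$, a vector $w\in\R^n$ and $r_0,r_1\geq0$ such that
$$
f\leq e^{r_0}p,\qquad g(\cdot+w)\leq e^{r_1}p,\qquad
r_0+r_1\leq21\sqrt{\frac{n\delta}{\tau}}+\frac{6\delta}{\tau}.
$$
\end{theo}

We replace $-\log f$ and $-\log g$ by smoothed maxima of affine functions with the same slopes. The logarithm of the integral becomes a concave function $\Phi$ of the finitely many intercepts. In Section~\ref{secvariation} we bound $-\Phi''$ from below by the square of a weighted $\ell_1$ norm, divided by $n+2$. One tangent plane of $\Phi$ then yields the majorant.

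The analytic input is a Bochner type estimate in moment coordinates. It was found in the OpenAI preprint \cite{OAI} on the logarithmic Brunn-Minkowski conjecture, and Liu, Sun, Xiong \cite{LSX} removed the symmetry assumption. Lemmas~\ref{tensor} and \ref{density} are theirs, and we include proofs for the reader's convenience. Lemma~\ref{variance} adapts their variance bound from powers of linear forms to exponentials. That a local $L_p$ Brunn-Minkowski inequality leads to volume stability was observed for symmetric bodies by Kolesnikov, Milman \cite{KoM}, Section~12. Passing to log-concave hulls and using concavity in $\lambda$ are devices from \cite{BD21}.

For Theorem~\ref{general}, we remove a small part of the epigraphs of $-\log f$ and $-\log g$ so that the remainder is minimal, in the spirit of Petridis' proof of Pl\"unnecke's inequality \cite{Pet12}. A minimal pair satisfies a reverse Pr\'ekopa-Leindler inequality, and this property is inherited by Minkowski sums. Adding a convex body and slowly shrinking it to a point, we show that the Minkowski combination of the pair is convex, or nearly so. Theorem~\ref{main} then applies.

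\section{Some properties of log-concave measures}
\label{secmoment}

We quote two results. The first one combines the existence and regularity of moment maps (Berman, Berndtsson \cite{BeB13}, Cordero-Erausquin, Klartag \cite{CoK15}) with the Hessian bound of Klartag \cite{Kla14}. In the present form, it is Lemma~3.1 of \cite{LSX}.

\begin{theo}
\label{moment}
Let $d\mu=e^{-V}dx$ be a centered probability measure on $\R^d$, where $V$ is smooth and $\nabla^2V\geq\epsilon I$ for some $\epsilon>0$. There is a smooth $\varphi:\R^d\to\R$ with $0<\nabla^2\varphi\leq\frac4\epsilon I$ such that $\nabla\varphi$ is a diffeomorphism of $\R^d$ that pushes $e^{-\varphi}dz$ forward to $\mu$.
\end{theo}

The second one is contained in Lemmas~5.4 and 5.5 and Theorem~5.14 of Lov\'asz, Vempala \cite{LoV07}, and is needed only in Section~\ref{secgeneral}. Here isotropic means centered with identity covariance.

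\begin{lemma}
\label{LV}
An isotropic log-concave density $p$ on $\R^d$ satisfies $p(x)\geq c^{-d}\max\{1,\sup p\}$ for $\|x\|\leq\frac19$. If $d=1$, then $p\leq1$ and $\int_0^\infty p\geq1/e$.
\end{lemma}

In the rest of this section, $\mu$ and $\varphi$ are as in Theorem~\ref{moment}, integrals are taken with respect to $\mu$, and repeated indices are summed. We write $x=\nabla\varphi(z)$, and view $T=\nabla^2\varphi(z)$ and the third derivatives $\varphi_{ijk}(z)$ as functions of $x$. Subscripts of $u$ and $V$ denote derivatives in $x$. The operators $\partial_i=\partial/\partial x_i$ and $D_i=\partial/\partial z_i=T_{ij}\partial_j$ have the formal adjoints
$$
\partial_i^*=V_i-\partial_i,\qquad D_i^*=x_i-D_i,
$$
and $D_i^*\psi=\partial_j^*(T_{ij}\psi)$ for every smooth $\psi$. Since $[\partial_j,\partial_i^*]=V_{ij}$ and $[D_j,D_i^*]=T_{ij}$, smooth compactly supported vector fields $\xi,\zeta$ satisfy
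\begin{eqnarray}
\label{Bx}
\int(\partial_i^*\xi_i)(\partial_j^*\zeta_j)&=&\int\partial_j\xi_i\,\partial_i\zeta_j+V_{ij}\xi_i\zeta_j,\\
\label{Bz}
\int(D_i^*\xi_i)(D_j^*\zeta_j)&=&\int D_j\xi_i\,D_i\zeta_j+T_{ij}\xi_i\zeta_j.
\end{eqnarray}
As in Fathi \cite{Fat19}, we consider the symmetric operator $\cL u=\partial_i^*D_iu=x_iu_i-T_{ij}u_{ij}$. For $u\in C_c^\infty(\R^d)$, we set
$$
H=\nabla^2u,\quad R=TH,\quad B=THT,\quad W_i=\partial_j^*B_{ij},\quad F=\partial_i^*W_i.
$$
Integration by parts gives, for every smooth $G$,
\begin{equation}
\label{pairing}
\int FG=\int\langle W,\nabla G\rangle=\int{\rm tr}(B\,\nabla^2G).
\end{equation}

\begin{lemma}
\label{tensor}
We have $F=\cL(\cL-1)u$ and
$$
\int F^2\geq\int\langle\nabla^2V\,W,W\rangle+\int{\rm tr}(\nabla^2V\,BT^{-1}B).
$$
\end{lemma}
\proof As $D_kT_{ij}=\varphi_{ijk}$ is symmetric in all indices,
$$
W_i=D_k^*R_{ik}=x_kT_{ia}u_{ak}-\varphi_{iak}u_{ak}-T_{ia}T_{kb}u_{akb}=D_i(\cL u-u).
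$$
This gives the formula for $F$, and shows that $N_{ij}=D_iW_j$ is symmetric.

The integrands below are invariant under linear changes of $x$, combined with the dual changes of $z$. At each point, we write them in linear coordinates in which $T=I$ at that point. In such coordinates, let
$$
J_{ijk}=u_{ijk},\qquad P_{ijk}=\varphi_{ija}u_{ak},\qquad S_{ijk}=\mbox{$\frac12$}(P_{ijk}+P_{kji}),
$$
so that $\partial_jB_{ik}=(J+2S)_{ijk}$ and $\partial_iR_{jk}=(J+P)_{ijk}$. Let $Q$ denote the last integral in the lemma. We compute
$$
\Lambda=\int W_k\,D_a^*u_{ak}=\int W_k\,\partial_j^*R_{jk}
$$
in three ways: by moving $D_a^*$ to the other factor, by \eqref{Bz} with $W_k=D_j^*R_{kj}$, and by \eqref{Bx} with $W_k=\partial_i^*B_{ik}$. The results are
\begin{eqnarray*}
\Lambda&=&\int\langle N,H\rangle,\\
\Lambda&=&\int\|J\|^2+\langle J,S\rangle+\|H\|^2,\\
\Lambda&=&Q+\int\langle J+2S,J+S\rangle.
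\end{eqnarray*}
Here $P$ was replaced by $S$, because it is only paired with tensors that are symmetric in the first and third index. It follows that
\begin{eqnarray*}
Q&=&\int\|H\|^2-2\langle J,S\rangle-2\|S\|^2,\\
\int\|N\|^2&=&\int\|N-H\|^2+\|H\|^2+2\|J\|^2+2\langle J,S\rangle.
\end{eqnarray*}
Hence $\int\|N\|^2-Q=\int\|N-H\|^2+2\|J+S\|^2\geq0$. On the other hand, \eqref{Bx} with $\xi=\zeta=W$ says that $\int F^2=\int\|N\|^2+\langle\nabla^2V\,W,W\rangle$.
\proofbox

\begin{lemma}
\label{density}
If $G\in L_2(\mu)$ is orthogonal to $\cL(\cL-1)u$ for all $u\in C_c^\infty(\R^d)$, then $G$ is affine.
\end{lemma}
\proof By elliptic regularity, $G$ is smooth, and $G_1=\cL G$ satisfies $\cL G_1=G_1$. Write $\Gamma(a,b)=\langle T\nabla a,\nabla b\rangle$ and $\Gamma(a)=\Gamma(a,a)$. Let $\chi(x)=\chi_1(x/r)$ for $r\geq1$, where $\chi_1\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ on the unit ball. As $T$ is bounded, $\Gamma(\chi)\leq C/r^2$ and $|\cL\chi|\leq C$, where $C$ denotes constants independent of $r$.

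Testing $\cL G_1=G_1$ against $\chi^6G_1$ gives $\int\chi^6\Gamma(G_1)\leq C\int\chi^4G_1^2$. Therefore
$$
\int\chi^4G_1^2=\int G\left(\chi^4G_1+G_1\cL(\chi^4)-2\Gamma(\chi^4,G_1)\right)
\leq C\|G\|_2\,\|\chi^2G_1\|_2.
$$
Letting $r\to\infty$, we get $G_1\in L_2(\mu)$, and then $\int\Gamma(G_1)<\infty$. The function $G_0=G-G_1$ satisfies $\cL G_0=0$, so $\int\Gamma(\chi G_0)=\int G_0^2\,\Gamma(\chi)\to0$, and $G_0$ is constant. For $u=\chi G_1$, the function $\cL u-u=G_1\cL\chi-2\Gamma(\chi,G_1)$ tends to zero in $L_2(\mu)$. By \eqref{pairing},
$$
\int{\rm tr}(THTH)=\int Fu=\int\cL u\,(\cL u-u)\to0,
$$
and hence $\nabla^2G_1=0$.
\proofbox

\section{The second variation of the integral}
\label{secvariation}

\begin{lemma}
\label{variance}
Let $E_i(x)=e^{\langle v_i,x\rangle+b_i}$ with $v_i\in\R^d\backslash\{o\}$, $i=1,\ldots,N$. Let $\theta\in\R^d$ be such that $\exp(-\langle\theta,x\rangle-\frac12\sum E_i)$ is integrable, and let $\mu$ be the probability measure with density proportional to $\exp(-\langle\theta,x\rangle-\sum E_i)$. If $m_i=\int E_i\,d\mu$ and $G=\sum a_iE_i$ with $a_i\in\R$, then
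$$
\min_{\xi\in\R^d}\Var_\mu(G-\langle\xi,x\rangle)\leq\sum a_i^2m_i-\frac{\left(\sum|a_i|m_i\right)^2}{d+\sum m_i}.
$$
\end{lemma}
\proof By dominated convergence, it suffices to prove this after multiplying the density by $e^{-\epsilon\|x\|^2/2}$ and renormalizing, where $\epsilon>0$. After a translation, the new $\mu=e^{-V}dx$ is centered, and $V$ is the sum of $\sum E_i$, of $\frac\epsilon2\|x\|^2$ and of an affine function. Thus Section~\ref{secmoment} applies, and $\nabla^2V\geq\sum E_i\,v_i\otimes v_i$.

As $T$ is bounded and $\mu$ has Gaussian decay, $\int\cL E_i\,d\mu=0$. Hence
$$
m_i':=\int\langle Tv_i,v_i\rangle E_i\,d\mu=\int\langle x,\nabla E_i\rangle\,d\mu,
\qquad \sum m_i'=d-\epsilon\int\|x\|^2d\mu\leq d.
$$
Let $u\in C_c^\infty(\R^d)$, and put $s_i=\int FE_i\,d\mu$. By \eqref{pairing},
$$
s_i=\int\langle W,v_i\rangle E_i\,d\mu=\int\langle Bv_i,v_i\rangle E_i\,d\mu.
$$
The Cauchy-Schwarz inequality and $\langle Bv,v\rangle^2\leq\langle Tv,v\rangle\langle BT^{-1}Bv,v\rangle$ give
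$$
\frac{s_i^2}{m_i}\leq\int\langle W,v_i\rangle^2E_i\,d\mu,\qquad
\frac{s_i^2}{m_i'}\leq\int\langle BT^{-1}Bv_i,v_i\rangle E_i\,d\mu.
$$
Summing and using Lemma~\ref{tensor}, we obtain $\sum s_i^2(1/m_i+1/m_i')\leq\int F^2d\mu$. Therefore
$$
\left(\int FG\,d\mu\right)^2=\left(\sum a_is_i\right)^2\leq\int F^2d\mu\cdot\sum a_i^2\,\frac{m_im_i'}{m_i+m_i'}.
$$
By \eqref{pairing} and Lemma~\ref{density}, the functions $F$ form a dense subspace of the orthogonal complement of the affine functions. So the minimum in the lemma is at most
$$
\sum a_i^2\,\frac{m_im_i'}{m_i+m_i'}=\sum a_i^2m_i-\sum\frac{a_i^2m_i^2}{m_i+m_i'}
\leq\sum a_i^2m_i-\frac{\left(\sum|a_i|m_i\right)^2}{\sum(m_i+m_i')}.\mbox{ \ \proofbox}
$$

Now let $y_1,\ldots,y_N\in\R^n$ contain $o$ in the interior of their convex hull, and let $\beta\geq1$. For $b\in\R^N$, we define
\begin{equation}
\label{Phidef}
\Phi(b)=\log\int_{\R^n}\left(\sum_{i=1}^Ne^{\beta(\langle y_i,x\rangle-b_i)}\right)^{-1/\beta}dx.
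\end{equation}
We identify an affine function $\ell$ on $\R^n$ with the vector $(\ell(y_i))_{i\leq N}$. Translating $x$ shows that
\begin{equation}
\label{invariance}
\Phi(b+\ell)=\Phi(b)+\ell(o).
\end{equation}
In particular, the positive numbers $\nu_i(b)=\partial\Phi/\partial b_i$ have sum $1$, and they do not change when $\ell$ is added to $b$.

\begin{prop}
\label{local}
For any $b,\psi\in\R^N$, there is an affine function $\ell$ such that
$$
-\left.\frac{d^2}{ds^2}\right|_{s=0}\Phi(b+s\psi)\geq\frac1{n+2}\left(\sum_{i=1}^N|\psi_i-\ell(y_i)|\,\nu_i(b)\right)^2.
$$
In particular, $\Phi$ is concave.
\end{prop}
\proof On $\R^{n+1}$, let $E_i(x,t)=e^{\beta(\langle y_i,x\rangle-b_i-t)}$ and $V=t+\sum E_i$. Integrating in $t$ first, we find that $\log\int e^{-V}-\Phi(b)$ depends only on $\beta$. Halving all the $E_i$ amounts to a change of $b$, so Lemma~\ref{variance} applies with $d=n+1$ to the probability measure $\mu$ proportional to $e^{-V}$. Differentiation under the integral sign gives $\nu_i(b)=\beta m_i$ and
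$$
-\left.\frac{d^2}{ds^2}\right|_{s=0}\Phi(b+s\psi)=\sum a_i^2m_i-\Var_\mu(G),
\mbox{ \ where $a_i=\beta\psi_i$, $G=\sum a_iE_i$}.
$$
By \eqref{invariance}, the left hand side is unchanged if $\psi$ is replaced by $\psi-\ell$. For $\ell(y)=\langle\zeta,(y,-1)\rangle$ with $\zeta\in\R^{n+1}$, this replacement subtracts $\partial_\zeta V$ and a constant from $G$. The covariance of $\partial_\zeta V$ and the vector $(x,t)$ equals $\zeta$. We can therefore choose $\ell$ so that the new $G$ is uncorrelated with $(x,t)$. Then the minimum in Lemma~\ref{variance} is $\Var_\mu(G)$, while $d+\sum m_i=n+1+1/\beta\leq n+2$.
\proofbox

\section{Proof of Theorem~\ref{majorant}}
\label{secmajorant}

The convex functions
$$
b^0(y)=\sup_x\left(\langle y,x\rangle+\log f(x)\right),\qquad
b^1(y)=\sup_x\left(\langle y,x\rangle+\log g(x)\right)
$$
are finite, and hence continuous. Put $b^s=(1-s)b^0+sb^1$. Choose a dense sequence $y_1,y_2,\ldots$ in $\R^n$, and regard $b^s$ as a vector in $\R^N$ through its values at $y_1,\ldots,y_N$. For $b\in\R^N$, consider the log-concave function
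$$
p_b(x)=\min_{i\leq N}e^{b_i-\langle y_i,x\rangle}.
$$
Then $f\leq p_{b^0}$ and $g\leq p_{b^1}$.

By \eqref{PLcond}, $b^\lambda$ is at most the Legendre transform of the convex function $-\log h$. As $N\to\infty$, the functions $p_{b^\lambda}$ thus decrease to a limit that is at most $h$ almost everywhere. We fix $N$ so large that $o$ is interior to $\conv\{y_1,\ldots,y_N\}$ and $\log\int p_{b^\lambda}\leq\frac32\delta$. Next we fix $\beta\geq1$ so that $\eta=(\log N)/\beta\leq\frac12\delta$. The function \eqref{Phidef} satisfies
$$
\Phi(b)\leq\log\int p_b\leq\Phi(b)+\eta.
$$
Hence the concave function $\phi(s)=\Phi(b^s)+\eta$ has $\phi(0),\phi(1)\geq0$ and $\phi(\lambda)\leq2\delta$. It follows that $0\leq\phi\leq2\delta/\tau$ on $[0,1]$, and in turn that $\phi'(\frac13)\leq6\delta/\tau$ and $\phi'(\frac23)\geq-6\delta/\tau$. So there is $s\in[\frac13,\frac23]$ with $-\phi''(s)\leq36\delta/\tau$.

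Proposition~\ref{local}, applied at $b^s$ in the direction $b^1-b^0$, provides an affine $\ell(y)=\langle w,y\rangle+\ell_0$ such that $\psi=b^1-b^0-\ell$ satisfies
$$
\sum|\psi_i|\,\nu_i(b^s)\leq\varrho:=\sqrt{108\,n\delta/\tau}.
$$
Let $b^*$ be the coordinatewise maximum of $b^0$ and $b^0+\psi$. The point $\bar b=b^0+s\psi=b^s-s\ell$ satisfies $0\leq b_i^*-\bar b_i\leq\frac23|\psi_i|$. By the concavity of $\Phi$ and \eqref{invariance},
$$
\log\int p_{b^*}\leq\eta+\Phi(\bar b)+\sum(b_i^*-\bar b_i)\,\nu_i(b^s)\leq\phi(s)-s\ell_0+\mbox{$\frac23$}\varrho.
$$
We have $f\leq p_{b^*}$ and $e^{-\ell_0}g(\cdot+w)\leq p_{b^1-\ell}\leq p_{b^*}$. Accordingly, we take $p=p_{b^*}/\int p_{b^*}$, $r_0=\log\int p_{b^*}$ and $r_1=r_0+\ell_0$. Both $r_0$ and $r_1$ are non-negative, as $f,g,p$ have integral one. Finally,
$$
\mbox{$\frac13$}(r_0+r_1)\leq(1-s)r_0+sr_1\leq\frac{2\delta}{\tau}+\mbox{$\frac23$}\varrho,
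$$
and $2\sqrt{108}<21$.
\proofbox

\section{Proof of Theorem~\ref{main} and its corollaries}
\label{secmain}

\noindent{\bf Proof of Theorem~\ref{main} } By scaling, we may assume that $\int f=\int g=1$. For any $w$, \eqref{PLcond} gives $h(x-\lambda w)\geq\min\{f(x),g(x-w)\}$. Comparing all three functions with this minimum shows that
\begin{equation}
\label{fgtoh}
\mbox{\eqref{stab} holds with }\omega=\|f-g(\cdot-w)\|_1+\varepsilon.
\end{equation}
This does not use the log-concavity of $h$. It remains to find $w$ with
\begin{equation}
\label{fg}
\|f-g(\cdot-w)\|_1\leq90\sqrt{n\varepsilon/\tau},
\end{equation}
and for this we may assume that $n\varepsilon/\tau\leq1$.

Truncate $f$ and $g$ to bounded functions with bounded support and with integral at least $e^{-\varepsilon}$, and normalize them to probability densities $f_0,g_0$. Then $\|f-f_0\|_1,\|g-g_0\|_1\leq2\varepsilon$, and Theorem~\ref{majorant} applies to $f_0$, $g_0$ and $e^\varepsilon h$ with $\delta=2\varepsilon$. The bound $f_0\leq e^{r_0}p$ yields $\|f_0-p\|_1=2\int(f_0-p)_+\leq2r_0$, and likewise for a translate of $g_0$. So a translate of $g$ is at distance at most
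$$
4\varepsilon+42\sqrt{2n\varepsilon/\tau}+24\varepsilon/\tau\leq90\sqrt{n\varepsilon/\tau}
$$
from $f$.
\proofbox

\noindent{\bf Optimality } We may assume that $\lambda=\tau$. For $\varepsilon\leq\tau/n$, let $r=1+\sqrt{\varepsilon/(n\tau)}$ and
$$
f={\bf 1}_{[0,1]^n},\qquad g=r^{-n}{\bf 1}_{[0,r]^n},\qquad h=r^{-n\lambda}{\bf 1}_{[0,1-\lambda+\lambda r]^n}.
$$
Since $\log\int h\leq n\lambda(r-1-\log r)\leq\varepsilon/2$, the triple is $\varepsilon$-extremal. If \eqref{stab} holds, then
$$
2\omega\geq\widetilde L_1(f,g)\geq2(1-r^{-n})\geq n(r-1)=\sqrt{n\varepsilon/\tau}.
$$

\noindent{\bf Proof of Corollary~\ref{corpair} } The least $h$ satisfying \eqref{PLcond} is log-concave, so we may work with this $h$. The claim then follows from \eqref{fg}, or from $\widetilde L_1\leq2$ if the deficit exceeds $1$.
\proofbox

\noindent{\bf Proof of Corollary~\ref{corbodies} } Let $K_0,L_0$ be the dilates of $K,L$ of volume one, and let $\lambda=|L|^{1/n}/(|K|^{1/n}+|L|^{1/n})$, so that $\tau\geq\frac12\sigma(K,L)^{-1/n}$. Corollary~\ref{corpair} gives
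$$
\frac{|K+L|^{\frac1n}}{|K|^{\frac1n}+|L|^{\frac1n}}=|(1-\lambda)K_0+\lambda L_0|^{\frac1n}
\geq\left(1+\frac{\tau A(K,L)^2}{10^4n}\right)^{\frac1n},
$$
and $(1+x)^{1/n}\geq1+\frac{x}{2n}$ for $x\in[0,1]$.
\proofbox

\noindent{\bf Proof of Corollary~\ref{cormany} } Let $g_i$ be formed like $h$ from the $f_j$, $j\neq i$, with the weights $\lambda_j/(1-\lambda_i)$. Then $1\leq(\int g_i)^{1-\lambda_i}\leq1+\varepsilon$, the function $h$ is log-concave, and $(f_i,g_i,h)$ is $\varepsilon$-extremal for $\lambda=1-\lambda_i$. Theorem~\ref{main} provides $u_i\in\R^n$ with
$$
\|f_i-h(\cdot+u_i)\|_1\leq\eta:=100\sqrt{n\varepsilon/\tau}+\varepsilon.
$$
Put $\bar u=\sum\lambda_iu_i$ and $k_i=\min\{f_i(\cdot-u_i),h\}$, so that $\int k_i\geq1-\eta$. If $z=\sum\lambda_ix_i$, then $\prod k_i(x_i)^{\lambda_i}$ is at most $h(z)$ by log-concavity, and at most $h(z-\bar u)$ by the definition of $h$. The Pr\'ekopa-Leindler inequality for $m$ functions gives $\int\min\{h,h(\cdot-\bar u)\}\geq1-\eta$. Hence $\|h-h(\cdot-\bar u)\|_1\leq2(\varepsilon+\eta)$, and we take $w_i=u_i-\bar u$.
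\proofbox

\section{Tight pairs of sets}
\label{sectight}

From now on, $d=n+1$. We write $x\diamond y=(1-\lambda)x+\lambda y$, and use the same notation for sets. For $S\subset\R^d$ and $\theta\in\R^d$, let
$$
|S|_\theta=\int_Se^{-\langle\theta,x\rangle}dx,\qquad \mm(S)=\int_Se^{-x_d}\,dx.
$$
We call a non-empty bounded set {\it solid} if it is open, or if it is compact and meets every neighborhood of each of its points in positive measure. If $X$ and $Y$ are solid, then so is $X\diamond Y$.

A {\it test} for $(X,Y)$ consists of Borel functions $u:X\to(0,\infty]$, $v:Y\to(0,\infty]$ and $w:X\diamond Y\to[0,\infty]$ such that $w(x\diamond y)\leq u(x)^{1-\lambda}v(y)^\lambda$ for all $x\in X$, $y\in Y$. This is \eqref{PLcond} with the inequality reversed. A pair $(X,Y)$ of solid sets is called {\it $\rho$-tight} if every test satisfies
$$
\int_{X\diamond Y}w\leq e^\rho\left(\int_Xu\right)^{1-\lambda}\left(\int_Yv\right)^\lambda.
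$$
Tightness is preserved by a common dilation. By H\"older's inequality, $(D,D)$ is $0$-tight for a bounded open convex set $D$. Taking $u=v=w=e^{-\langle\theta,\cdot\rangle}$, we see that a $\rho$-tight pair satisfies
\begin{equation}
\label{tilts}
|X\diamond Y|_\theta\leq e^\rho\,|X|_\theta^{1-\lambda}|Y|_\theta^\lambda\mbox{ \ for all $\theta\in\R^d$}.
\end{equation}

For compact sets $X,Y$ of positive measure, let
$$
\Delta(X,Y)=\log\mm(X\diamond Y)-(1-\lambda)\log\mm(X)-\lambda\log\mm(Y).
$$
This is non-negative by the Pr\'ekopa-Leindler inequality.

\begin{lemma}
\label{prune}
If $\Delta(X_0,Y_0)\leq\delta$ and $\kappa>0$, then there is a $(\delta+2\kappa)$-tight pair of compact sets $X\subset X_0$, $Y\subset Y_0$ with
$$
\Delta(X,Y)\leq\delta,\qquad\mm(X)\geq e^{-\delta/\kappa}\mm(X_0),\qquad\mm(Y)\geq e^{-\delta/\kappa}\mm(Y_0).
$$
\end{lemma}
\proof Let $\Psi(X,Y)=\Delta(X,Y)-\kappa\log\mm(X)-\kappa\log\mm(Y)$. By a subpair we mean a pair of compact subsets of positive measure. As $\Delta\geq0$, the functional $\Psi$ is bounded below on the subpairs of $(X_0,Y_0)$, and any subpair with $\Psi\leq\Psi(X_0,Y_0)$ satisfies the three displayed inequalities.

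For $j\geq1$, choose a subpair $(X_j,Y_j)$ of $(X_{j-1},Y_{j-1})$ that does not increase $\Psi$, and comes within $1/j$ of the infimum over all such subpairs. The intersections $X=\bigcap X_j$ and $Y=\bigcap Y_j$ have positive measure, and $\Psi(X,Y)\leq\lim\Psi(X_j,Y_j)$. Thus $(X,Y)$ minimizes $\Psi$ among its own subpairs. Replacing $X$ and $Y$ by the supports of their Lebesgue measures does not increase $\Psi$, so we may assume that they are solid. Let $Z=X\diamond Y$, and let $P_X,P_Y,P_Z$ be the normalized restrictions of $\mm$. Minimality means that every subpair $(X',Y')$ satisfies
\begin{equation}
\label{minimal}
P_Z(X'\diamond Y')\geq P_X(X')^{1-\lambda+\kappa}P_Y(Y')^{\lambda+\kappa}.
\end{equation}

Let $(u,v,w)$ be a test, and let $Q_u,Q_v,Q_w$ be the quantile functions under $P_X,P_Y,P_Z$. For $q\in(0,1)$, we apply \eqref{minimal} to compact sets exhausting $\{u\leq Q_u(q)\}$ and $\{v\leq Q_v(q)\}$ in measure. This gives $Q_w(q^{1+2\kappa})\leq Q_u(q)^{1-\lambda}Q_v(q)^\lambda$. By H\"older's inequality,
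\begin{eqnarray*}
\int w\,dP_Z&=&(1+2\kappa)\int_0^1Q_w(q^{1+2\kappa})\,q^{2\kappa}\,dq\\
&\leq&e^{2\kappa}\left(\int u\,dP_X\right)^{1-\lambda}\left(\int v\,dP_Y\right)^\lambda.
\end{eqnarray*}
Multiplying $u,v,w$ by $e^{x_d}$ produces another test. For that test, the last inequality says that $(X,Y)$ is $(\Delta(X,Y)+2\kappa)$-tight.
\proofbox

\begin{lemma}
\label{sums}
If $(X,Y)$ is $\rho$-tight and $(X',Y')$ is a $\rho'$-tight pair of open sets, then $(X+X',Y+Y')$ is $(\rho+\rho')$-tight.
\end{lemma}
\proof Let $Z=X\diamond Y$ and $Z'=X'\diamond Y'$. The function $p_X(x)=|X\cap(x-X')|$ is positive on $X+X'$, because $X$ is solid and $X'$ is open. Define $p_Y$ and $p_Z$ in the same way. The Brunn-Minkowski inequality gives $p_Z(x\diamond y)\geq p_X(x)^{1-\lambda}p_Y(y)^\lambda$. So if $(u,v,w)$ is a test for $(X+X',Y+Y')$, then so is $(u/p_X,v/p_Y,w/p_Z)$.

For $x'\in X'$, let $\bar u(x')=\int_X(u/p_X)(x+x')\,dx$, and define $\bar v$ on $Y'$ and $\bar w$ on $Z'$ similarly. The tightness of $(X,Y)$, used for each fixed $x',y'$, shows that $(\bar u,\bar v,e^{-\rho}\bar w)$ is a test for $(X',Y')$. By Fubini's theorem, $\int_{X'}\bar u=\int_{X+X'}u$, and likewise for $v$ and $w$. The tightness of $(X',Y')$ completes the proof.
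\proofbox

For a bounded open set $S\neq\emptyset$, we measure its distance from convexity by
$$
\eta(S)=\sup_{\theta\in\R^d}\log\frac{|\conv S|_\theta}{|S|_\theta}.
$$
The next statement is a weighted form of Kneser's lemma on parallel sets \cite{Kne51}.

\begin{lemma}
\label{kneser}
If $S$ is solid, $D$ is a bounded open convex set and $0<s<t$, then $\eta(S+sD)\leq\eta(S+tD)+d\log(t/s)$.
\end{lemma}
\proof Fix $\theta$. Translating $D$ does not affect the ratios in question. We may thus assume that $\langle\theta,\cdot\rangle$ attains its minimum over the closure of $D$ at $o$. Then $sD\subset tD$, so $|\conv S+sD|_\theta\leq|\conv S+tD|_\theta$. As in the previous proof,
$$
t^{-d}\,|S+tD|_\theta=\int_S\int_D\frac{e^{-\langle\theta,x+ty\rangle}}{|S\cap(x+t(y-D))|}\,dy\,dx.
$$
The integrand is non-increasing in $t$, since $\langle\theta,y\rangle\geq0$ and the convex set $y-D$ contains $o$. Hence $|S+sD|_\theta\geq(s/t)^d|S+tD|_\theta$.
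\proofbox

\section{Proof of Theorem~\ref{general}}
\label{secgeneral}

We begin with two criteria for a Minkowski sum to be exactly convex. Both use the following fact. If $K\subset\R^d$ is bounded, open and convex and $z\in K$, then $\log|K|_\theta+\langle\theta,z\rangle$ tends to infinity with $\|\theta\|$. Its gradient is $z$ minus the barycenter of the probability density $p_{K,\theta}={\bf 1}_Ke^{-\langle\theta,\cdot\rangle}/|K|_\theta$. We write $B(x,r)$ for the closed Euclidean ball with center $x$ and radius $r$.

\begin{lemma}
\label{twofold}
There is an absolute constant $c_0>1$ with the following property. Let $\eta_0=(\tau/(c_0\sqrt d))^d$, and let $(X,Y)$ be an $\eta_0$-tight pair of open sets. If $\eta(X)$, $\eta(Y)$ and $\eta(X\diamond Y)$ are at most $\eta_0$, then $X\diamond Y$ is convex.
\end{lemma}
\proof Let $K=\conv X$, $L=\conv Y$ and $z\in K\diamond L=\conv(X\diamond Y)$. Choose $\theta$ minimizing $(1-\lambda)\log|K|_\theta+\lambda\log|L|_\theta+\langle\theta,z\rangle$. Then the barycenters $a$ of $p=p_{K,\theta}$ and $b$ of $q=p_{L,\theta}$ satisfy $a\diamond b=z$.

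By \eqref{tilts}, $|K\diamond L|_\theta\leq e^{2\eta_0}|K|_\theta^{1-\lambda}|L|_\theta^\lambda$. As $d\geq2$, we have $d\eta_0/\tau\leq c_0^{-2}$. For large $c_0$, \eqref{fg} in $\R^d$ shows that $p$ is within $L_1$ distance $\frac12$ of a translate of $q$. Let $\sigma_p,\sigma_q$ be the standard deviations of a non-zero linear functional under $p$ and $q$. Its distribution under $p$ gives mass at least $\frac34$ to an interval of length $4\sigma_p$. Under $q$, some interval of this length has mass at least $\frac12$, while the density is at most $1/\sigma_q$ by Lemma~\ref{LV}. Thus $\sigma_q\leq8\sigma_p$, and by symmetry $\sigma_p\leq8\sigma_q$.

We choose linear coordinates in which $p$ has identity covariance. By Lemma~\ref{LV}, $p\geq c^{-d}$ on $B(a,\frac1{72})$ and $q\geq c^{-d}$ on $B(b,\frac1{72})$. Since $\int_{\R^d\backslash X}p\leq\eta_0$ and $\int_{\R^d\backslash Y}q\leq\eta_0$, the parts of these balls outside $X$ and $Y$, respectively, have measure at most $c^d\eta_0$. Let $\xi$ be uniformly distributed in $B(o,\frac1{72})$. Each of the events $a-\lambda\xi\not\in X$ and $b+(1-\lambda)\xi\not\in Y$ has probability at most $(c\sqrt d/\tau)^d\eta_0$, which is less than $\frac12$ for large $c_0$. For a suitable $\xi$, we get $z=(a-\lambda\xi)\diamond(b+(1-\lambda)\xi)\in X\diamond Y$.
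\proofbox

Let $S^{(k)}=\frac1k(S+\ldots+S)$, with $k$ summands.

\begin{lemma}
\label{manyfold}
If $S\subset\R^d$ is bounded and open with $\eta(S)\leq\frac1{100}$, then $S^{(k)}=\conv S$ for all $k\geq cd^3$.
\end{lemma}
\proof Let $K=\conv S$ and $z\in K$. Choose $\theta$ so that $p=p_{K,\theta}$ has barycenter $z$. After an affine map, $z=o$ and $p$ is isotropic. The function $p_0=p\,{\bf 1}_{\R^d\backslash S}$ has integral at most $\frac1{100}$.

First we find a ball in $S+S$. Let $q(x)=\inf_{\|v\|\leq r}p(x+v)$, where $0<r<\frac19$. Log-concavity and Lemma~\ref{LV} give $q((1-9r)x)\geq c^{-9rd}p(x)$, so $\int q\geq0.9$ for $r=1/(c_1d)$ with a large absolute constant $c_1$. As $q\leq p$, Chebyshev's inequality shows that the convolution $q*q$ has integral at least $0.79$ over $B(o,10\sqrt d)$. Hence some point $y$ of this ball satisfies $(q*q)(y)>2(p*p_0)(y)$.

Let $\|v\|\leq r$, and consider the measure $q(x)q(y-x)\,dx$. It gives mass at most $(p*p_0)(y)$ to $\{x:x\not\in S\}$. The same holds for $\{x:y+v-x\not\in S\}$, because $q(x)\leq p(x-v)$ and $q(y-x)\leq p(y+v-x)$. So these two sets do not cover $\R^d$, and we conclude that $B(y,r)\subset S+S$.

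Next let $S_0=S\cap B(o,10\sqrt d)$, whose complement has $p$-mass at most $0.02$. By Lemma~\ref{LV}, each half-space $\{\langle\cdot,e\rangle>0.1\}$, $\|e\|=1$, has $p$-mass more than $0.26$. Therefore $\conv S_0$ contains the interior of $B(o,0.1)$. Let $m=\lceil20d^{3/2}/r\rceil$, and let $j>100m\sqrt d$ be an integer. Then $-my\in j\,\conv S_0$. By the Shapley-Folkman lemma (\cite{Sch14}, Theorem~3.1.2), $-my$ is a sum of $j$ points of $\conv S_0$, all but at most $d$ of which lie in $S_0$. So it is within distance $20d^{3/2}\leq mr$ of a sum of $j$ points of $S_0$. As every point of $B(my,mr)$ is a sum of $2m$ points of $S$, we get $o\in S^{(j+2m)}$. Since $m\leq cd^{5/2}$, the lemma follows.
\proofbox

\noindent{\bf Proof of Theorem~\ref{general} } We may assume that $\int f=\int g=1$. We set
$$
\kappa=\tau\eta_0/6\mbox{ \ in case (i)},\qquad\kappa=\varepsilon^{2/3}d^{-4/3}\mbox{ \ in case (ii)},
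$$
with $\eta_0$ from Lemma~\ref{twofold}. In both cases, the claimed $\omega$ exceeds a large multiple of $\varepsilon/\kappa$, and the theorem is trivial if $\omega\geq3$. We may thus assume that $\varepsilon/\kappa$ is smaller than any given absolute constant.

Let ${\rm epi}\,f=\{(x,t)\in\R^d:e^{-t}\leq f(x)\}$, so that $\mm({\rm epi}\,f)=\int f$. Choose compact sets $X_0\subset{\rm epi}\,f$ and $Y_0\subset{\rm epi}\,g$ with $\mm(X_0),\mm(Y_0)\geq e^{-\varepsilon}$. By \eqref{PLcond}, $X_0\diamond Y_0\subset{\rm epi}\,h$, and hence $\Delta(X_0,Y_0)\leq2\varepsilon$. Lemma~\ref{prune} provides a $3\kappa$-tight pair of compact sets $X\subset X_0$, $Y\subset Y_0$ with
\begin{equation}
\label{pruned}
\Delta(X,Y)\leq2\varepsilon,\qquad\mm(X),\mm(Y)\geq1-3\varepsilon/\kappa.
\end{equation}
Let $Z=X\diamond Y$. We claim that
\begin{equation}
\label{hull}
\zeta:=\log\frac{\mm(\conv Z)}{\mm(Z)}
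\mbox{ \ vanishes in case (i), and is at most $cd^3\kappa$ in case (ii).}
\end{equation}

Let $D$ be a translate of the interior of $\conv X+\conv Y$ that contains $o$. For $t>0$, let $X_t=X+tD$, $Y_t=Y+tD$ and $Z_t=Z+tD=X_t\diamond Y_t$. Each pair $(X_t,Y_t)$ is $3\kappa$-tight by Lemma~\ref{sums}. Carath\'eodory's theorem gives $X+d\,\conv X=(d+1)\conv X$, and similarly for $Y$. So $X_t$, $Y_t$ and $Z_t$ are convex for $t>d$.

In case (i), let $\bar\eta(t)=\max\{\eta(X_t),\eta(Y_t),\eta(Z_t)\}$, and suppose that $\bar\eta(t)\leq\eta_0$. Then $Z_t$ is convex by Lemma~\ref{twofold}. The Pr\'ekopa-Leindler inequality and \eqref{tilts} yield
$$
|\conv X_t|_\theta^{1-\lambda}\,|\conv Y_t|_\theta^\lambda\leq|Z_t|_\theta\leq e^{3\kappa}|X_t|_\theta^{1-\lambda}|Y_t|_\theta^\lambda
$$
for all $\theta$, and hence $\bar\eta(t)\leq3\kappa/\tau=\eta_0/2$. By Lemma~\ref{kneser}, $\bar\eta(s)\leq\eta_0$ for all $s\in[e^{-\eta_0/(2d)}t,t]$. Starting from $t>d$ and iterating, we find that $\eta(Z_t)=0$ for all $t>0$.

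In case (ii), $\lambda=\frac12$, so $(Y_t,X_t)$ is $3\kappa$-tight as well. Adding it to $(X_t,Y_t)$, we see from Lemma~\ref{sums} that $(Z_t,Z_t)$ is $6\kappa$-tight, and then that $(Z_t^{(j)},Z_t^{(j)})$ is $6j\kappa$-tight. By \eqref{tilts}, $|Z_t^{(2j)}|_\theta\leq e^{6j\kappa}|Z_t^{(j)}|_\theta$. Let $k\leq cd^3$ be a power of two to which Lemma~\ref{manyfold} applies. Multiplying over $j=1,2,4,\ldots,k/2$ gives
$$
|Z_t^{(k)}|_\theta\leq e^{6k\kappa}|Z_t|_\theta\mbox{ \ for all $\theta$}.
$$
Thus $\eta(Z_t)\leq\frac1{100}$ implies $\eta(Z_t)\leq6k\kappa$. We may assume that $6k\kappa\leq\frac1{200}$, because $d^4\kappa=(\varepsilon/\kappa)^2$. The same iteration with Lemma~\ref{kneser} shows that $\eta(Z_t)\leq6k\kappa$ for all $t>0$.

In both cases, \eqref{hull} follows by letting $t\to0$, as $Z_t$ decreases to the compact set $Z$.

To return to functions, let $f_1(x)=\int_\R{\bf 1}_X(x,t)e^{-t}dt$, and define $g_1$ from $Y$ and $\tilde h$ from $\conv Z$ in the same way. Then $f_1\leq f$ and $g_1\leq g$. By the one-dimensional Pr\'ekopa-Leindler inequality, $\tilde h$ is log-concave and $(f_1,g_1,\tilde h)$ satisfies \eqref{PLcond}. This triple is $2(2\varepsilon+\zeta)$-extremal by \eqref{pruned} and \eqref{hull}. Applying \eqref{fg} to its normalization, and using \eqref{pruned} once more, we obtain $w\in\R^n$ with
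$$
\|f-g(\cdot-w)\|_1\leq\frac{c\,\varepsilon}{\kappa}+c\sqrt{\frac{n(\varepsilon+\zeta)}{\tau}}.
$$
Since $Z\subset{\rm epi}\,h$ and $\mm(Z)\geq1-3\varepsilon/\kappa$, we also have
$$
\|h-\tilde h\|_1\leq\left(\int h-\mm(Z)\right)+\mm((\conv Z)\backslash Z)\leq\frac{c\,\varepsilon}{\kappa}+c\,\zeta.
$$
In case (i), $\zeta=0$ and $1/\kappa\leq(cn/\tau)^{n+2}$. In case (ii), $\varepsilon/\kappa$ and $\sqrt{n(\varepsilon+\zeta)}$ are both at most $c(n^4\varepsilon)^{1/3}$. The theorem now follows from \eqref{fgtoh}.
\proofbox

\begin{thebibliography}{99}

\bibitem{BB10} K.M. Ball, K.J. B\"or\"oczky: Stability of the Pr\'ekopa-Leindler inequality. Mathematika, 56 (2010), 339--356.

\bibitem{BB11} K.M. Ball, K.J. B\"or\"oczky: Stability of some versions of the Pr\'ekopa-Leindler inequality. Monatsh. Math., 163 (2011), 1--14.

\bibitem{BeB13} R.J. Berman, B. Berndtsson: Real Monge-Amp\`ere equations and K\"ahler-Ricci solitons on toric log Fano varieties. Ann. Fac. Sci. Toulouse Math., 22 (2013), 649--711.

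\bibitem{BD21} K.J. B\"or\"oczky, A. De: Stability of the Pr\'ekopa-Leindler inequality for log-concave functions. Adv. Math., 386 (2021), 107810. arXiv:2007.15304.

\bibitem{BFR} K.J. B\"or\"oczky, A. Figalli, J.P.G. Ramos: A quantitative stability result for the Pr\'ekopa-Leindler inequality for arbitrary measurable functions. arXiv:2201.11564.

\bibitem{CoK15} D. Cordero-Erausquin, B. Klartag: Moment measures. J. Funct. Anal., 268 (2015), 3834--3866.

\bibitem{Dub77} S. Dubuc: Crit\`eres de convexit\'e et in\'egalit\'es int\'egrales. Ann. Inst. Fourier, 27 (1977), 135--165.

\bibitem{Fat19} M. Fathi: Stein kernels and moment maps. Ann. Probab., 47 (2019), 2172--2185.

\bibitem{FHT} A. Figalli, P. van Hintum, M. Tiba: Sharp quantitative stability for the Pr\'ekopa-Leindler and Borell-Brascamp-Lieb inequalities. arXiv:2501.04656, version 2 (2026).

\bibitem{FMP09} A. Figalli, F. Maggi, A. Pratelli: A refined Brunn-Minkowski inequality for convex sets. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 26 (2009), 2511--2519.

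\bibitem{FMP10} A. Figalli, F. Maggi, A. Pratelli: A mass transportation approach to quantitative isoperimetric inequalities. Invent. Math., 182 (2010), 167--211.

\bibitem{FiR} A. Figalli, J.P.G. Ramos: Improved stability versions of the Pr\'ekopa-Leindler inequality. arXiv:2410.01122.

\bibitem{Har18} D. Harutyunyan: Quantitative anisotropic isoperimetric and Brunn-Minkowski inequalities for convex sets with improved defect estimates. ESAIM Control Optim. Calc. Var., 24 (2018), 479--494.

\bibitem{Kla14} B. Klartag: Logarithmically-concave moment measures I. In: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2116, Springer, 2014, 231--260.

\bibitem{Kne51} M. Kneser: \"Uber den Rand von Parallelk\"orpern. Math. Nachr., 5 (1951), 241--251.

\bibitem{KoM} A.V. Kolesnikov, E. Milman: Local $L^p$-Brunn-Minkowski inequalities for $p<1$. Mem. Amer. Math. Soc., 277 (2022).

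\bibitem{Lei72} L. Leindler: On a certain converse of H\"older's inequality II. Acta Sci. Math. (Szeged), 33 (1972), 217--223.

\bibitem{LSX} Y. Liu, Q. Sun, G. Xiong: The centered logarithmic Brunn-Minkowski inequality. arXiv:2610.10152.

\bibitem{LoV07} L. Lov\'asz, S. Vempala: The geometry of logconcave functions and sampling algorithms. Random Structures Algorithms, 30 (2007), 307--358.

\bibitem{MaR} J.M. Machado, J.P.G. Ramos: A height transportation approach to the quantitative Pr\'ekopa-Leindler inequality. arXiv:2611.03295.

\bibitem{OAI} OpenAI: The logarithmic Brunn-Minkowski conjecture. Preprint, September 23, 2026, github.com/openai/math.

\bibitem{Pet12} G. Petridis: New proofs of Pl\"unnecke-type estimates for product sets in groups. Combinatorica, 32 (2012), 721--733.

\bibitem{Pre73} A. Pr\'ekopa: On logarithmic concave measures and functions. Acta Sci. Math. (Szeged), 34 (1973), 335--343.

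\bibitem{Sch14} R. Schneider: Convex Bodies: The Brunn-Minkowski Theory. Second edition, Cambridge University Press, 2014.

\bibitem{Seg12} A. Segal: Remark on stability of Brunn-Minkowski and isoperimetric inequalities for convex bodies. In: Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2050, Springer, 2012, 381--391.

\end{thebibliography}

\end{document}
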